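\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\NM}{\operatorname{NM}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hess}{\nabla^2}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}

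\begin{document}

\title[Non-manifold points of Ricci limit spaces]{Non-Manifold Points of Ricci Limit Spaces without Volume Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq4$, we construct a noncollapsed limit of closed
$n$-manifolds with positive Ricci curvature whose non-manifold points
form a set of positive $(n-2)$-dimensional Hausdorff measure. Every
tangent cone of this limit splits off $\R^{n-2}$ and is homeomorphic to
$\R^n$. This disproves the conjecture of Cheeger and Colding that
noncollapsed Ricci limit spaces are topological manifolds outside
codimension four. Both the codimension two and the range $n\geq4$ are
optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

This paper concerns the topological regularity of noncollapsed Ricci
limit spaces. These are the pointed Gromov--Hausdorff limits $(X,d,p)$
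of complete manifolds $(M_j^n,g_j,p_j)$ with
\begin{align}
 \Ric_{g_j}\geq-(n-1)g_j,\qquad \Vol_{g_j}B_{p_j}(1)\geq v>0.
 \label{eq:noncollapsed}
\end{align}
Let $\cS_k(X)$ be the set of points at which no tangent cone splits off
$\R^{k+1}$. Cheeger and Colding \cite[Conjecture~0.7]{CC97} conjectured
that
\begin{align}
 \text{the interior of }X\setminus\cS_{n-4}(X)
 \text{ is a topological manifold.}
 \label{eq:conj-interior}
\end{align}

Let $\NM(X)$ be the closed set of points that have no open neighborhood
homeomorphic to $\R^n$. The conjecture, which is also associated with
Anderson and Gang Tian, is often stated in the form
\begin{align}
 \dim_{\cH}\NM(X)\leq n-4;
 \label{eq:conj-dimension}
\end{align}
see \cite{Naber20,BPS24} for discussions. The blow-down of the product
of $\R^{n-4}$ with the Eguchi--Hanson space attains this value.

Cheeger and Colding \cite{CC97} proved $\dim_{\cH}\NM(X)\leq n-2$.
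Cheeger, Wenshuai Jiang and Naber \cite{CJN21} showed that $\NM(X)$
lies in an $(n-2)$-rectifiable set and that
\begin{align}
 \cH^{n-2}\bigl(\NM(X)\cap B_p(1)\bigr)\leq C(n,v).
 \label{eq:CJN}
\end{align}
For $n=3$, Simon \cite{Simon12} and Simon and Topping \cite{ST21}
established the conjecture: in this case $\NM(X)=\emptyset$.

The conjecture also holds under stronger hypotheses. If
$|\Ric_{g_j}|\leq n-1$, Cheeger and Naber \cite{CN15} proved that $X$
is a manifold outside a closed set of codimension four, and Wenshuai
Jiang and Naber \cite{JN21} obtained
\begin{align}
 \cH^{n-4}\bigl(\NM(X)\cap B_p(1)\bigr)\leq C(n,v).
\end{align}
Gang Liu and Sz\'ekelyhidi \cite{LS22} proved that compact noncollapsed
limits of polarized K\"ahler manifolds with a lower Ricci bound are
homeomorphic to normal projective varieties.

Under \eqref{eq:noncollapsed} alone, Bru\`e, Pigati and Semola
\cite{BPS24} verified the corresponding assertion for cones. If
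$\R^{n-3}\times C(Z)$ is a noncollapsed Ricci limit space, then $Z$ is
homeomorphic to $\Sph^2$. If $\R^{n-4}\times C(Z)$ is one, then $Z$ is
a topological three-manifold.

Several constructions go in the other direction. Perelman
\cite{Perelman97} found noncollapsed four-manifolds with positive Ricci
curvature and arbitrarily large second Betti number. Menguy
\cite{Menguy00} obtained a four-dimensional noncollapsed limit with
infinite topology near a point, which is compatible with
\eqref{eq:conj-dimension}. Nan Li and Naber \cite{LN20} constructed
metrically singular sets of Cantor type in codimension two, in spaces
that are topological manifolds. Without the volume bound, Hupp, Naber
and Kai-Hsiang Wang \cite{HNW25} and Shengxuan Zhou
\cite{Zhou24,Zhou26} constructed collapsed limits in which no open set
is a manifold. To our knowledge, \eqref{eq:conj-interior} and
\eqref{eq:conj-dimension} have remained open for every $n\geq4$.

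For $0<\alpha\leq1$, let $C_\alpha$ be the flat two-dimensional cone of
total angle $2\pi\alpha$, so that $C_1=\R^2$. We prove the following.

\begin{theorem}\label{thm:main}
Let $n\geq4$, and let $K\subset\Sph^{n-2}$ be nonempty, compact and
nowhere dense. There are smooth closed Riemannian manifolds
$(M_j^n,g_j)$ with
\begin{align*}
 \Ric_{g_j}>g_j,\qquad \Vol_{g_j}M_j\geq v(n)>0,
\end{align*}
which converge in the Gromov--Hausdorff sense to a space $X$ with the
following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item At each point of $X$ the tangent cone is unique, and it is
isometric to $\R^{n-2}\times C_\alpha$ for some $\alpha\in(0,1]$. In
particular, $\cS_{n-3}(X)=\emptyset$.
\item The set $\NM(X)$ is bi-Lipschitz homeomorphic to $K$.
\item For every open set $U$ meeting $\NM(X)$, the group
$H_{n-2}(U;\Z)$ has infinite rank.
\end{enumerate}
\end{theorem}

By (i), the interior of $X\setminus\cS_{n-4}(X)$ is all of $X$, so
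\eqref{eq:conj-interior} is false. If $K$ has positive measure, then
\begin{align}
 \cH^{n-2}\bigl(\NM(X)\bigr)>0.
\end{align}
Thus \eqref{eq:conj-dimension} is false as well, and \eqref{eq:CJN}
cannot be improved even to the vanishing of the measure. There is no
conflict with \cite{BPS24}, because all tangent cones of $X$ are
homeomorphic to $\R^n$.

The construction starts from an idea of Guoyi Xu \cite{Xu26}. In his
counterexample to Shing-Tung Yau's question on the integral of scalar
curvature (see also Tianze Hao and Jintian Zhu \cite{HZ26}), he uses
metrics
\begin{align}
 N(r,t)^2\dd r^2+a(r,t)^2\dd t^2+b(r,t)^2\dd\phi^2
 \label{eq:Xu-form}
\end{align}
whose lapse $N$ depends on the latitude $t$ and is largest on the
rotation axis. The cross-sectional Laplacian of $N$ then supplies
positive radial Ricci curvature near the axis, where the
cross-sectional curvature is concentrated. These two positive terms
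together control the mixed component.

We apply this idea at a point of a conical edge of codimension two,
with a lapse that stays close to one. It produces Ricci curvature of
order $\ell^{-2}$ at distance $\ell$ from the edge, for arbitrarily
small $\ell$, and it leaves the metric unchanged outside a prescribed
ball. If the cone angle is below a dimensional constant, this curvature
suffices for a surgery on a circle linking the edge. We then perform
such surgeries in disjoint balls accumulating on $K$.

The other ingredients also have precedents. Attaching topology along a
singular locus is the strategy of \cite{Perelman97,Menguy00}. Cones
with slowly varying cross-sections were studied by Colding and Naber
\cite{CoN13}. Surgery on short circles in positive Ricci curvature goes
back to Ji-Ping Sha and DaGang Yang \cite{SY91} and to Anderson
\cite{Anderson90}. Infinitely many balls are removed from the base of a
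warped product in \cite{Zhou24}, where the fibers collapse. The proof
below uses only standard curvature formulas. In
Section~\ref{sec:edge} we choose the coefficients one at a time, so that
the role of the lapse can be seen.

\section{Construction of the perturbation along the edge}\label{sec:edge}

Put $m=n-1\geq3$. We write $h_0$ for the Euclidean metric of $\R^m$,
$B(x,R)$ for its open balls, and $\partial$ for Cartesian derivatives.
Tensors are measured in the Euclidean operator norm unless a metric is
indicated. The coordinate on $\Sph^1$ is $\phi\in\R/(2\pi\Z)$. Fix a
smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$
and to $0$ on $[3/4,\infty)$. In this section $C$ depends only on $n$.

\textbf{Step (1). Reduction to the orbit space.}
A \emph{triple} $(W,h,b)$ consists of a compact connected $m$-manifold
$W$ with boundary, a metric $h$ and a function $b$. We require that $h$
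and $b$ be smooth up to the boundary, that $b>0$ in the interior, and
that $b=0$ and $\dd b\neq0$ on $\partial W$. Collapsing the circles
over $\partial W$ in $W\times\Sph^1$ gives a closed $n$-manifold
$M(W)$. For a constant $\beta>0$, consider
\begin{align}
 g=h+\beta^2b^2\dd\phi^2.
 \label{eq:warped}
\end{align}
Taking the infimum of lengths of curves defines a pseudodistance on
$W\times\Sph^1$ and a distance on $M(W)$. At $x\in\partial W$, the
rescalings of $h$ and $b$ converge to a constant metric and a linear
function on a half-space. Hence the tangent cone of $M(W)$ at $x$ is
\begin{align}
 \R^{n-2}\times C_\alpha,\qquad \alpha=\beta|\dd b|_h(x),
 \label{eq:edge-cone}
\end{align}
whenever $\alpha\leq1$.

Define
\begin{align}
 P=b\Ric_h-\Hess_hb,\qquad Q=-\Delta_hb.
 \label{eq:PQ}
\end{align}
By \eqref{eq:app-warped}, the inequality $\Ric_g\geq\lambda g$ holds
over the interior of $W$ exactly when
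\begin{align}
 P\geq\lambda bh,\qquad Q\geq\lambda b.
 \label{eq:criterion}
\end{align}
We abbreviate this condition to $\Ric(h,b)\geq\lambda$. It does not
involve $\beta$, so $\beta$ can be chosen last.

Our background triple is
\begin{align}
 W_0=\{x\in\R^m:|x|\leq1\},\qquad h=h_0,\qquad
 b_0=\frac{1-|x|^2}{2}.
 \label{eq:background}
\end{align}
Here $P=h_0$, $Q=m$ and $b_0\leq1/2$, so $\Ric(h_0,b_0)\geq2$.

\textbf{Step (2). The linearized inequalities.}
On $\R^m\setminus\{0\}$ put
\begin{align*}
 z=x_m,\qquad r=|x|,\qquad t=z/r,\qquad e=\partial_r.
\end{align*}
Near a boundary point, the background is modeled on a flat half-space
$\{z\geq\ell\}$ with $b=z-\ell$. For a symmetric two-tensor $\gamma$,
let $\cR[\gamma]$ be the linearization of the Ricci tensor at $h_0$,
and put
\begin{align*}
 \cC[\gamma]_{ij}
 =\tfrac12(\partial_i\gamma_{jm}+\partial_j\gamma_{im}
           -\partial_m\gamma_{ij}).
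\end{align*}
Thus $\cC[\gamma]$ is the $z$-component of the linearized connection.
If $b=z-\ell$ is held fixed and $h_0$ is varied in the direction
$\gamma$, the variations of $P$ and $Q$ are
\begin{align}
 b\,\cR[\gamma]+\cC[\gamma]\qquad\text{and}\qquad\tr\cC[\gamma].
 \label{eq:linearized}
\end{align}

We want both to be positive for a tensor $\gamma$ that decays as
$r\to\infty$. For $0<\sigma\leq1/2$ and smooth functions $F,G$, take
\begin{align}
 \gamma=2r^{-\sigma}F(t)\dd r^2-\dd w\otimes\dd z-\dd z\otimes\dd w,
 \qquad w=r^{1-\sigma}G(t).
 \label{eq:gamma}
\end{align}
Its Cartesian components are homogeneous of degree $-\sigma$. The first
term is the derivative at $\varepsilon=0$ of
\begin{align}
 N(r,t)^2\dd r^2+r^2g_{\Sph^{m-1}},\qquad
 N=1+\varepsilon r^{-\sigma}F(t).
 \label{eq:lapse}
\end{align}
The remaining part is the Lie derivative of $h_0$ along
$-w\partial_z$. It contributes $0$ to $\cR$ and $-\Hess w$ to $\cC$.

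On the unit sphere, $|\nabla t|^2=1-t^2$ and
$\Hess t=-t\,g_{\Sph^{m-1}}$. Let $\xi$ be a Euclidean unit vector
orthogonal to $e$. Formulas \eqref{eq:app-lapse-connection} and
\eqref{eq:app-lapse-Ricci} give
\begin{align}
 r^{1+\sigma}\cC[\gamma](e,e)
 &=\sigma(1-\sigma)G-\sigma tF-(1-t^2)F',
 \label{eq:Cee}\\
 r^{1+\sigma}\cC[\gamma](e,\xi)&=(\sigma G'+tF')\xi_m,
 \label{eq:Cev}\\
 r^{1+\sigma}\cC[\gamma](\xi,\xi)
 &=tG'-(1-\sigma)G-G''\xi_m^2+2tF,
 \label{eq:Cvv}\\
 r^{2+\sigma}\cR[\gamma](e,e)
 &=-\Delta_{\Sph^{m-1}}\bigl(F(t)\bigr)-(m-1)\sigma F.
 \label{eq:Ree}
\end{align}

\textbf{Step (3). Sign conditions on the edge.}

\begin{lemma}\label{lem:obstruction}
If $\cC[\gamma]$ is positive definite along $\{t=0\}$, then $G(0)<0$
and $F'(0)<0$.
\end{lemma}

\begin{proof}
Since $m\geq3$, we can choose $\xi$ with $\xi_m=0$. Then
\eqref{eq:Cvv} at $t=0$ gives $G(0)<0$. By \eqref{eq:Cee},
$F'(0)<\sigma(1-\sigma)G(0)<0$.
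\end{proof}

Consequently, a lapse depending only on $r$ cannot work in
\eqref{eq:gamma}. As in \eqref{eq:Xu-form}, the lapse has to decrease
away from the axis.

\textbf{Step (4). Choice of $F$ and $G$.}
We take the simplest admissible lapse, $F=-t$. Suppose that $z>0$ and
$0\leq b\leq z$, and put
\begin{align*}
 T=r^{1+\sigma}\bigl(b\,\cR[\gamma]+\cC[\gamma]\bigr).
\end{align*}
The right side of \eqref{eq:Ree} equals $-(m-1)(1-\sigma)t$, and
$b/r\leq t$. Hence
\begin{align*}
 T(e,e)\geq\sigma(1-\sigma)G+1-mt^2.
\end{align*}
The lapse has contributed $1$ on the edge. We use half of this amount
to make $G(0)$ negative, and we offset $-mt^2$ by a linear term:
\begin{align}
 F(t)=-t,\qquad G(t)=\frac{mt-\frac12}{\sigma(1-\sigma)}.
 \label{eq:FG}
\end{align}
For $0\leq t\leq1$ it follows that
\begin{align}
 T(e,e)&\geq\tfrac12+mt(1-t)\geq\tfrac12,
 \label{eq:Tee}\\
 r^{1+\sigma}\cC[\gamma](e,e)&=\tfrac12+mt-(1-\sigma)t^2>0,
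 \label{eq:Cee-final}\\
 r^{1+\sigma}\cC[\gamma](e,\xi)
 &=\Bigl(\frac m{1-\sigma}-t\Bigr)\xi_m,
 \label{eq:Cev-final}\\
 r^{1+\sigma}\cC[\gamma](\xi,\xi)
 &=\frac1{2\sigma}+\frac{mt}{1-\sigma}-2t^2\geq\frac1{2\sigma}.
 \label{eq:Cvv-final}
\end{align}

\textbf{Step (5). Choice of $\sigma$.}
The tensor $\cR[\gamma]=\cR[-2zr^{-1-\sigma}\dd r^2]$ does not involve
$G$. Therefore $|\cR[\gamma]|\leq Cr^{-2-\sigma}$, uniformly for
$0<\sigma\leq1/2$. Since $b\leq r$, there is $C_1=C_1(n)$, independent
of $\sigma$, such that
\begin{align*}
 |T(e,\xi)|\leq C_1,\qquad T(\xi,\xi)\geq\frac1{2\sigma}-C_1.
\end{align*}
For real numbers $u_1,u_2$, \eqref{eq:Tee} then gives
\begin{align*}
 T(u_1e+u_2\xi,u_1e+u_2\xi)
 \geq\frac{u_1^2}4+\Bigl(\frac1{2\sigma}-C_1-4C_1^2\Bigr)u_2^2.
\end{align*}
Fix $\sigma=\frac12(1+C_1+4C_1^2)^{-1}$. Using also
\eqref{eq:Cee-final} and \eqref{eq:Cvv-final}, we obtain
\begin{align}
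 b\,\cR[\gamma]+\cC[\gamma]\geq\tfrac14r^{-1-\sigma}h_0,\qquad
 \tr\cC[\gamma]\geq r^{-1-\sigma}
 \label{eq:linear-positive}
\end{align}
at every point with $z>0$, for every number $b\in[0,z]$. From now on
$\gamma$ is fixed and depends only on $n$.

\begin{proposition}\label{prop:edge}
There are $R_*\in(0,1/4)$ and $c_*>0$, depending only on $n$, with the
following property. Let $y\in\partial W_0$ and $0<R\leq R_*$. For all
sufficiently small $\ell>0$, there is a smooth metric $h$ on $W_0$,
equal to $h_0$ outside $B(y,R)$, such that
\begin{align}
 |h-h_0|\leq\tfrac1{10},\qquad \Ric(h,b_0)\geq\tfrac32.
 \label{eq:edge-global}
\end{align}
On the ball $B((1-\ell)y,\ell/2)$ it satisfies
\begin{align}
 \Ric(h,b_0)\geq c_*\ell^{-2},\qquad
 \ell|\partial h|+\ell^2|\partial^2h|\leq1.
 \label{eq:edge-local}
\end{align}
\end{proposition}

\begin{proof}
Place the origin of the coordinates of Step~(2) at the exterior point
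$(1+\ell)y$, with $\partial_z=-y$. In terms of the original position
$x\in W_0$,
\begin{align*}
 z=1+\ell-\langle x,y\rangle\geq\ell,\qquad
 r=|x-(1+\ell)y|\geq|x-y|.
\end{align*}
Since $b_0=1-\langle x,y\rangle-\frac12|x-y|^2$ and $\nabla b_0=-x$,
\begin{align}
 0\leq b_0\leq z\leq r,\qquad |\nabla b_0-\partial_z|\leq r.
 \label{eq:b0-comparison}
\end{align}

For $0<\varepsilon<1$, define
\begin{align}
 h=h_0+\varepsilon\ell^\sigma\zeta(r/R)\gamma,\qquad
 q=\varepsilon(\ell/r)^\sigma\leq\varepsilon.
 \label{eq:h-definition}
\end{align}
This tensor is smooth on $W_0$ and equals $h_0$ outside $B(y,R)$. By
homogeneity,
\begin{align}
 |h-h_0|+r|\partial h|+r^2|\partial^2h|\leq Cq.
 \label{eq:h-derivatives}
\end{align}
We require $C\varepsilon\leq1/10$. As $r\geq\ell$, this gives the
asserted bounds for $h$ and its derivatives.

In Cartesian coordinates,
$-(\Hess_hb_0)_{ij}=\delta_{ij}+\Gamma_{ij}^k\partial_kb_0$. By
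\eqref{eq:h-derivatives}, the Christoffel symbols and the Ricci tensor
of $h$ differ from their linearizations by $O(q^2/r)$ and $O(q^2/r^2)$,
respectively. On $\{r\leq R/2\}$, \eqref{eq:b0-comparison} therefore
yields
\begin{align*}
 P&=h_0+\varepsilon\ell^\sigma
       \bigl(b_0\cR[\gamma]+\cC[\gamma]\bigr)+O(q^2/r+q),\\
 Q&=m+\varepsilon\ell^\sigma\tr\cC[\gamma]+O(q^2/r+q).
\end{align*}
The errors are at most $C(\varepsilon+R_*)q/r$. Fix $\varepsilon$ and
$R_*$, depending only on $n$, so that $C(\varepsilon+R_*)\leq1/8$. By
\eqref{eq:linear-positive},
\begin{align}
 P\geq\Bigl(1+\frac q{8r}\Bigr)h_0,\qquad Q\geq m+\frac q{8r}
 \qquad(r\leq R/2).
 \label{eq:PQ-lower}
\end{align}

On $\{r\geq R/2\}$, the $C^2$ norm of $h-h_0$ tends to zero with
$\ell$. Thus $P\geq\frac9{10}h_0\geq\frac9{11}h$ and $Q\geq1$ on all of
$W_0$ when $\ell$ is small. Since $b_0\leq1/2$, this proves
\eqref{eq:edge-global}.

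On $B((1-\ell)y,\ell/2)$ we have $b_0\leq r\leq5\ell/2$ and
$q\geq2\varepsilon/5$. For $\ell\leq R/5$, \eqref{eq:PQ-lower} applies
there and gives \eqref{eq:edge-local} with $c_*=\varepsilon/200$.
\end{proof}

\section{Circle surgery and the local model}\label{sec:surgery}

Removing an open ball from the interior of $W$ changes $M(W)$ by a
surgery on a circle. We call an open ellipsoid $D\subset\R^m$ a
\emph{hole} if it is a ball for a constant metric $h'$ with
$|h'-h_0|\leq1/10$. Since $\frac\pi2\sqrt{11/9}<2$, any two points
$x,x'\in\partial D$ are joined in $\partial D$ by an arc of Euclidean
length at most $2|x-x'|$.

\begin{lemma}\label{lem:hole}
Let $\Lambda,c>0$. Suppose that $h,b$ are smooth on $B(0,1/2)$ and
\begin{align*}
 |h-h_0|\leq\tfrac1{10},\qquad b\geq\tfrac14,\qquad
 \|h\|_{C^2}+\|b\|_{C^2}\leq\Lambda,\qquad \Ric(h,b)\geq c.
\end{align*}
Then there are a hole $D$ with $\overline D\subset B(0,1/4)$ and a
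smooth pair $(\widetilde h,\widetilde b)$ on $B(0,1/2)\setminus D$,
equal to $(h,b)$ outside $B(0,1/4)$, such that $\widetilde b$ vanishes
exactly on $\partial D$ and
\begin{align*}
 &\Ric(\widetilde h,\widetilde b)\geq c/2,\qquad
 C^{-1}h_0\leq\widetilde h\leq Ch_0,\qquad 0\leq\widetilde b\leq C,\\
 &0<|\dd\widetilde b|_{\widetilde h}\leq C\quad\text{on }\partial D.
\end{align*}
The constant $C$ depends only on $n,\Lambda,c$.
\end{lemma}

\begin{proof}
Every constant and parameter in this proof depends only on
$n,\Lambda,c$. We make a linear change of coordinates and multiply $b$
by a constant so that $h(0)=h_0$ and $b(0)=1$. Both changes are
controlled, preserve the Ricci bound, and will be undone at the end.
Put
\begin{align*}
 s=|x|,\qquad g=h+b^2\dd\phi^2,\qquad g^0=h_0+\dd\phi^2.
\end{align*}
Then $|g-g^0|\leq Cs$. All metrics below are convex combinations and
conformal multiples of metrics of the form \eqref{eq:warped}, with
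coefficients independent of $\phi$. They therefore have the same form.

We first make the metric rotationally symmetric near $s=0$. Consider
\begin{align*}
 \overline g=g^0+\chi(s)(g-g^0),\qquad 0\leq\chi\leq1,\qquad
 s|\chi'|+s^2|\chi''|\leq\tau\leq1.
\end{align*}
Uniformly in $\chi$, we have
\begin{align}
 |\overline g-g^0|\leq Cs,\qquad |\partial\overline g|\leq C,\qquad
 |\Ric_{\overline g}|_{\overline g}\leq C(1+\tau/s).
 \label{eq:gbar-bounds}
\end{align}
In particular,
\begin{align*}
 \Hess_{\overline g}s=\frac{h_0-\dd s^2}{s}+O(1),\qquad
 \Delta_{\overline g}s=\frac{m-1}{s}+O(1).
\end{align*}
By \eqref{eq:app-conformal}, there is $s_1>0$ such that, for all such
$\chi$ and all $0<\eta\leq1$,
\begin{align}
 \Ric_{e^{-2\eta s}\overline g}
 \geq\Ric_{\overline g}+\frac\eta{2s}\overline g
 \qquad(0<s\leq s_1).
 \label{eq:conformal-gain}
\end{align}
We take $s_1$ so small that $\{s\leq s_1\}$ lies in the original ball
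$B(0,1/4)$.

Put $\psi=\eta s\zeta(s/s_1)$. Fix $\eta$ so small that
$(n-2)\eta^2\leq c$ and that $e^{-2\psi}g$ has Ricci curvature at least
$c/2$ on $\{s\geq s_1/2\}$. Next fix $\tau$ and $s_2<s_1/2$ so small
that
\begin{align*}
 C(s_2+\tau)\leq\eta/4,\qquad \frac\eta{4s_2}\geq c,
\end{align*}
with $C$ as in \eqref{eq:gbar-bounds}. Let $\chi$ be a slowly varying
function of $\log s$ which equals $1$ for $s\geq s_2$ and $0$ for
$s\leq s_3$, where $0<s_3<s_2$. By \eqref{eq:gbar-bounds} and
\eqref{eq:conformal-gain}, the metric $e^{-2\psi}\overline g$ has Ricci
curvature at least $c$ on $\{0<s\leq s_1/2\}$. It equals
$e^{-2\eta s}g^0$ on $\{s\leq s_3\}$.

We now open the hole. For $0<a<s_3/2$ and $s\geq a$, put
\begin{align*}
 u=(a/s)^{m-2},\qquad \varrho=s(1+u)^{2/(m-2)},\qquad
 V=\Bigl(\frac{1-u}{1+u}\Bigr)^2=1-4(a/\varrho)^{m-2}.
\end{align*}
The Riemannian Schwarzschild metric is
\begin{align}
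 g^a=(1+u)^{4/(m-2)}h_0+V\dd\phi^2
 =V^{-1}\dd\varrho^2+\varrho^2g_{\Sph^{m-1}}+V\dd\phi^2.
 \label{eq:Schwarzschild}
\end{align}
By Proposition~\ref{prop:curvature}(d), it is Ricci flat,
$\Hess\varrho\geq0$, $|\dd\varrho|^2=V\leq1$, and
\begin{align*}
 \Delta\varrho=\frac{(m-2)(1-V)+(m-1)V}{\varrho}\geq\frac1\varrho.
\end{align*}
On $\{a<s\leq s_3/2\}$ we have $\varrho\leq4s\leq2s_2$. Thus
\eqref{eq:app-conformal} gives
\begin{align*}
 \Ric_{e^{-2\eta\varrho}g^a}
 \geq\Bigl(\frac\eta\varrho-(n-2)\eta^2\Bigr)g^a
 \geq c\,g^a\geq c\,e^{-2\eta\varrho}g^a.
\end{align*}
On $\{a\leq s\leq s_3\}$, replace the metric by
\begin{align*}
 \zeta(s/s_3)e^{-2\eta\varrho}g^a
 +\bigl(1-\zeta(s/s_3)\bigr)e^{-2\eta s}g^0.
\end{align*}
As $a\to0$, this converges to $e^{-2\eta s}g^0$ in $C^2$ on
$\{s_3/2\leq s\leq s_3\}$. Fix $a$ so small that its Ricci curvature is
at least $c/2$ there, and set $D=\{s<a\}$.

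Near $\partial D$ the resulting pair is
\begin{align*}
 \widetilde h=e^{-2\eta\varrho}(1+u)^{4/(m-2)}h_0,\qquad
 \widetilde b=e^{-\eta\varrho}\frac{1-u}{1+u}.
\end{align*}
It is smooth up to $s=a$, where
\begin{align*}
 |\dd\widetilde b|_{\widetilde h}=\frac{m-2}{2^{1+2/(m-2)}a}.
\end{align*}
This number depends only on $n,\Lambda,c$. The remaining bounds follow
from $0\leq u\leq1$.
\end{proof}

\begin{proposition}\label{prop:local-model}
There is $C_0=C_0(n)\geq2$ with the following property. For every
$y\in\partial W_0$ and $0<R\leq R_*$, there are a hole $D$ with
$\overline D\subset B(y,R)\cap\operatorname{int}W_0$ and a triple
$(W_0\setminus D,h,b)$, equal to $(h_0,b_0)$ outside $B(y,R)$, such that
\begin{align}
 &\Ric(h,b)\geq\tfrac32,\qquad
 C_0^{-1}h_0\leq h\leq C_0h_0,\qquad b\leq C_0b_0,\nonumber\\
 &|\dd b|_h\leq C_0\quad\text{on }\partial W_0\cup\partial D.
 \label{eq:local-model}
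\end{align}
\end{proposition}

\begin{proof}
Take $h$ from Proposition~\ref{prop:edge}. On $B((1-\ell)y,\ell/2)$ we
have $\ell/4\leq b_0\leq3\ell/2$. In the coordinate
$\widehat x=(x-(1-\ell)y)/\ell$, the pair $(\ell^{-2}h,\ell^{-1}b_0)$
therefore satisfies the hypotheses of Lemma~\ref{lem:hole}, with
$c=c_*$ and $\Lambda=\Lambda(n)$. Apply the lemma and scale back.

On this ball the new Ricci curvature is at least $c_*/(2\ell^2)$, which
exceeds $3/2$ for small $\ell$. The new warping function is at most
$C\ell\leq4Cb_0$ there. The quantity $|\dd b|_h$ is invariant under the
rescaling, so it is bounded on $\partial D$ in terms of $n$. On
$\partial W_0$ it is at most $2$ by \eqref{eq:edge-global}.
\end{proof}

\begin{remark}
The essential point is that $C_0$ does not depend on $R$. One could
apply Lemma~\ref{lem:hole} directly to the background at distance
$\ell$ from the edge. The rescaled Ricci bound $c$ would then tend to
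zero with $\ell$, the bound for $|\dd b|$ on $\partial D$ would
degenerate, and we would have to let $\beta\to0$. The scale-invariant
bound \eqref{eq:edge-local}, which comes from the lapse, is what
prevents volume collapse.
\end{remark}

\section{The limit space and the counterexample}\label{sec:limit}

In this section $C,C'$ depend only on $n$. Fix $K$ as in
Theorem~\ref{thm:main}, and identify $\Sph^{n-2}$ with $\partial W_0$.
Since $K$ is nowhere dense, there is a sequence of distinct points
$y_i\in\partial W_0\setminus K$, $i\geq1$, whose set of accumulation
points is exactly $K$. To obtain it, choose for each $k$ finitely many
new points outside $K$ which form a set at Hausdorff distance less than
$1/k$ from $K$.

Each $y_i$ is isolated in this sequence. We can thus choose radii
\begin{align}
 0<R_i\leq\min\{R_*,2^{-i}\dist(y_i,K)\}
 \label{eq:radii}
\end{align}
such that the sets $U_i=W_0\cap\overline{B(y_i,R_i)}$ are pairwise
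disjoint. They miss $K$, and every point outside $K$ has a neighborhood
meeting only finitely many of them.

Let $D_i\subset U_i$ be the hole given by
Proposition~\ref{prop:local-model} for $(y_i,R_i)$. Inserting the
local models in $U_1,\dots,U_j$ gives a triple
\begin{align*}
 (W_j,h_j,b_j),\qquad W_j=W_0\setminus(D_1\cup\dots\cup D_j).
\end{align*}
Because the $U_i$ are disjoint, it satisfies the bounds in
\eqref{eq:local-model} with the same constant $C_0$. Fix
\begin{align}
 \beta=\frac1{2C_0}.
 \label{eq:beta}
\end{align}
For $j\geq0$, let $d_j$ be the pseudodistance of
$h_j+\beta^2b_j^2\dd\phi^2$ on $W_j\times\Sph^1$. Let $X_j$ be the
corresponding metric space, which is homeomorphic to $M(W_j)$. By
\eqref{eq:edge-cone} and \eqref{eq:beta}, all its cone angles are at
most $\pi$. Put
\begin{align*}
 W_\infty=\bigcap_jW_j,\qquad Y=W_\infty\times\Sph^1,\qquad
 Z=\partial W_0\cup\bigcup_i\partial D_i.
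\end{align*}

\begin{lemma}\label{lem:limit}
The restrictions of $d_j$ to $Y$ converge uniformly to a pseudodistance
$d$, and $X_j$ converges to $X=Y/\{d=0\}$ in the Gromov--Hausdorff
sense. The space $X$ is homeomorphic to the quotient of $Y$ obtained by
collapsing the circles over $Z$. Every point of $X$ not lying over $K$
has a neighborhood isometric to an open subset of some $X_j$.
\end{lemma}

\begin{proof}
Join two points $x,x'\in W_j$ by a segment, and replace each chord
through a hole by an arc in the boundary of that hole. This at most
doubles the Euclidean length. Adding an arc in the circle over $x$ and
using \eqref{eq:local-model}, we obtain
\begin{align}
 C^{-1}|x-x'|\leq d_j\bigl((x,\phi),(x',\phi')\bigr)
 \leq C|x-x'|+Cb_0(x).
 \label{eq:distance-bounds}
\end{align}
On $U_j$ we have $b_0\leq R_j$. Hence the parts of $X_{j-1}$ and $X_j$
lying over $U_j$ have diameter at most $CR_j$.

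The two metrics agree outside $U_j$. Given a curve for one of them with
endpoints in $W_j\times\Sph^1$, consider its first and last points over
$U_j$. Neither lies over $D_j$. We may replace the portion between them
by a curve of length at most $CR_j$ for the other metric. This proves
\begin{align}
 |d_j-d_{j-1}|\leq CR_j\qquad\text{on }W_j\times\Sph^1.
 \label{eq:one-step}
\end{align}
By \eqref{eq:radii}, $\sum_jR_j<\infty$, so $d_j$ converges uniformly
on $Y$. Moreover, $Y$ is $(C\sup_{i>j}R_i)$-dense in $X_j$. The
Gromov--Hausdorff convergence follows.

The bounds \eqref{eq:distance-bounds} pass to $d$. Thus $d$ separates
points with different base points. Near any $x\notin K$, the pair
$(h_j,b_j)$ is independent of $j$ for large $j$. By the lower bound in
\eqref{eq:distance-bounds}, sufficiently short curves starting over
$x$ stay in this region. This proves the local isometry, and it shows
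that the circle over $x$ is not collapsed if $x\notin Z$. Each circle
over $Z$ has zero $d_j$-diameter for large $j$. Finally, $d$ is
continuous, being a uniform limit. The natural map from the compact
quotient of $Y$ onto $X$ is therefore a continuous bijection, and hence
a homeomorphism.
\end{proof}

We regard $Z$, and in particular $K$, as a subset of $X$. Since $b_0=0$
on $K$, \eqref{eq:distance-bounds} gives
\begin{align}
 C^{-1}|x-x'|\leq d(x,x')\leq C|x-x'|\qquad(x,x'\in K).
 \label{eq:K-bilipschitz}
\end{align}

\begin{lemma}\label{lem:tangent}
At every $x\in K$, the tangent cone of $X$ is unique and isometric to
$\R^{n-2}\times C_\beta$.
\end{lemma}

\begin{proof}
Let $Y(s)$ be the part of $Y$ over $B(x,s)$. On $W_0\cap B(x,s)$ we
have $b_0\leq s$. By \eqref{eq:distance-bounds}, the $d_j$-diameter of
$Y(s)$ is at most $Cs$ for every $j$. The lower bound in
\eqref{eq:distance-bounds} then shows that almost minimizing curves
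between points of $Y(s)$ stay over $B(x,C's)$, with $C'\geq1$
independent of $j$. Consequently, $d_i=d_{i-1}$ on $Y(s)$ unless $U_i$
meets $B(x,C's)$.

Let $i(s)$ be the least index for which $U_i$ meets this ball. Each
$U_i$ is closed and misses $x$, so $i(s)\to\infty$ as $s\to0$. If $U_i$
meets the ball, \eqref{eq:radii} gives
\begin{align*}
 R_i\leq2^{-i}|y_i-x|\leq2^{-i}(C's+R_i),
 \qquad\text{hence}\qquad R_i\leq2^{1-i}C's.
\end{align*}
Summing \eqref{eq:one-step} over these indices yields
\begin{align}
 |d-d_0|\leq C2^{-i(s)}s=o(s)\qquad\text{on }Y(s).
 \label{eq:small-distortion}
\end{align}
The same bound for $R_i$ shows that every point of $X_0$ over $B(x,s)$
is at $d_0$-distance $o(s)$ from $Y$. In both $X$ and $X_0$, the metric
ball of radius $s/C$ about $x$ lies over $B(x,s)$. The two spaces
therefore have the same tangent cones at $x$. Since $|\dd b_0|=1$ on
$\partial W_0$, the assertion follows from \eqref{eq:edge-cone}.
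\end{proof}

\begin{lemma}\label{lem:homology}
The classes of the spheres $\partial D_i\subset X$ are linearly
independent in $H_{n-2}(X;\Z)$. For each $j$, the classes of
$\partial D_1,\dots,\partial D_j$ are linearly independent in
$H_{n-2}(M(W_j);\Z)$.
\end{lemma}

\begin{proof}
Let $\pi:X\to W_\infty$ be the projection, which is continuous by
\eqref{eq:distance-bounds}. Let $o_i$ be the center of $D_i$. Since
$o_i\notin W_\infty$, the map
\begin{align*}
 \Pi_i:X\to\Sph^{n-2},\qquad
 \Pi_i(p)=\frac{\pi(p)-o_i}{|\pi(p)-o_i|},
\end{align*}
is continuous. Its restriction to $\partial D_i$ is a homeomorphism.
For $k\neq i$, its restriction to $\partial D_k$ has degree zero,
because $o_i\notin\overline{D_k}$. This proves the first assertion. The
same maps are defined on $M(W_j)$ for $i\leq j$ and prove the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The triple $(W_j,h_j,\beta b_j)$ satisfies
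$\Ric(h_j,\beta b_j)\geq3/2$, and $|\dd(\beta b_j)|_{h_j}\leq1/2$ on
$\partial W_j$. Apply Lemma~\ref{lem:smoothing} with
$\epsilon=\epsilon_j\to0$. It gives a smooth metric $g_j$ on
$M_j=M(W_j)$ such that $\Ric_{g_j}>g_j$ and the distance of $g_j$
differs from $d_j$ by at most $\epsilon_j$. By Lemma~\ref{lem:limit},
$(M_j,g_j)$ converges to $X$.

Since $R_*<1/4$, the pair $(h_j,b_j)$ equals $(h_0,b_0)$ on $B(0,1/2)$.
If the $\epsilon_j$ are small enough, it follows that
\begin{align*}
 \Vol_{g_j}M_j\geq\pi\beta\int_{B(0,1/2)}b_0\dd x=:v(n)>0.
\end{align*}

At points not lying over $K$, assertion (i) follows from
Lemma~\ref{lem:limit} and \eqref{eq:edge-cone}. At points of $K$ it is
Lemma~\ref{lem:tangent}.

Let $U\subset X$ be an open set containing a point $x\in K$. A
subsequence of $y_i$ converges to $x$, and $R_i\to0$. By
\eqref{eq:distance-bounds}, $U$ contains infinitely many of the spheres
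$\partial D_i$. Their classes are independent in $H_{n-2}(U;\Z)$,
because they are independent in $H_{n-2}(X;\Z)$. Hence $H_{n-2}(U;\Z)$
has infinite rank, and $U$ is not homeomorphic to $\R^n$. This shows
that $K\subset\NM(X)$. All other points are manifold points by
Lemma~\ref{lem:limit}. Thus $\NM(X)=K$, which proves (iii), and
\eqref{eq:K-bilipschitz} proves (ii).
\end{proof}

\begin{corollary}\label{cor:rescaling}
For every $n\geq4$ there are $\beta\in(0,1)$ and smooth closed pointed
$n$-manifolds $(\widehat M_k,\widehat g_k,p_k)$ with
$\Ric_{\widehat g_k}>0$ which converge to $\R^{n-2}\times C_\beta$,
based at a point of the edge, such that
\begin{align*}
 \operatorname{rank}\Bigl(H_{n-2}(B_{p_k}(1);\Z)\to
 H_{n-2}(\widehat M_k;\Z)\Bigr)\longrightarrow\infty.
\end{align*}
\end{corollary}

\begin{proof}
Fix $x\in K$. For each $k$, the ball of radius $1/(2k)$ about $x$ in
$X$ contains at least $k$ of the spheres $\partial D_i$. Choose $j(k)$
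so large that $k$ such spheres lie in the ball of radius $1/k$ about
$x$ in $M_{j(k)}$, and that the pointed Gromov--Hausdorff distance
between $(M_{j(k)},x)$ and $(X,x)$ is at most $k^{-2}$. By
Lemmas~\ref{lem:tangent} and~\ref{lem:homology}, the manifolds
$(M_{j(k)},k^2g_{j(k)},x)$ have the required properties.
\end{proof}

\section{Appendix}\label{sec:appendix}

\begin{proposition}\label{prop:curvature}
The following formulas hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For $g=h+b^2\dd\phi^2$ and $e_\phi=b^{-1}\partial_\phi$, the
mixed Ricci components vanish, and
\begin{align}
 \Ric_g|_{TW}=\Ric_h-\frac{\Hess_hb}{b},\qquad
 \Ric_g(e_\phi,e_\phi)=-\frac{\Delta_hb}{b}.
 \label{eq:app-warped}
\end{align}
\item In dimension $n$,
\begin{align}
 \Ric_{e^{-2\psi}g}
 =\Ric_g+(n-2)(\Hess\psi+\dd\psi\otimes\dd\psi)
 +\bigl(\Delta\psi-(n-2)|\dd\psi|^2\bigr)g.
 \label{eq:app-conformal}
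\end{align}
\item Let $h=N^2\dd r^2+r^2g_S$, where $g_S=g_{\Sph^{m-1}}$, and let
$i,j,k$ index coordinates on the sphere. The Christoffel symbols that
involve $N$ are
\begin{align}
 \Gamma^r_{rr}=\frac{N_r}N,\quad
 \Gamma^r_{ri}=\frac{N_i}N,\quad
 \Gamma^k_{rr}=-\frac{Ng_S^{ki}N_i}{r^2},\quad
 \Gamma^r_{ij}=-\frac{r(g_S)_{ij}}{N^2}.
 \label{eq:app-lapse-connection}
\end{align}
Moreover,
\begin{align}
 \Ric_h(\partial_r,\partial_r)
 =-\frac{N\Delta_{g_S}N}{r^2}+\frac{(m-1)N_r}{rN}.
 \label{eq:app-lapse-Ricci}
\end{align}
\item For $V=1-A\varrho^{2-m}>0$ with $A$ constant, the metric
$V^{-1}\dd\varrho^2+\varrho^2g_S+V\dd\phi^2$ is Ricci flat. The
eigenvalues of $\Hess\varrho$ are $V'/2$, with multiplicity two, and
$V/\varrho$, with multiplicity $m-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (a) and (b) are the warped product and conformal change formulas;
see \cite[9.106 and 1.159]{Besse87}.

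In (c), the Christoffel symbols are read off from the metric. The
spheres $\{r=\text{constant}\}$ have unit normal $\nu=N^{-1}\partial_r$,
principal curvatures $1/(rN)$, and mean curvature $H=(m-1)/(rN)$.
Substitution into
\begin{align*}
 \Ric_h(\nu,\nu)=-\frac{\partial_rH}N-\frac{m-1}{r^2N^2}
 -\frac{\Delta_{g_S}N}{r^2N}
\end{align*}
gives \eqref{eq:app-lapse-Ricci}.

In (d), differentiation along the unit vector $\sqrt V\partial_\varrho$
gives the Hessian. The Ricci eigenvalues of this doubly warped product
are
\begin{align*}
 -\frac{V''}2-\frac{(m-1)V'}{2\varrho}\qquad\text{and}\qquad
 \frac{(m-2)(1-V)}{\varrho^2}-\frac{V'}\varrho,
\end{align*}
and both vanish for the given $V$.
\end{proof}

\begin{lemma}\label{lem:smoothing}
Let $(W,h,b)$ be a triple with $\Ric(h,b)\geq3/2$ and $|\dd b|_h<1$ on
$\partial W$. For every $\epsilon>0$ there is a triple
$(W,\widetilde h,\widetilde b)$ with
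\begin{align}
 |\widetilde h-h|_h\leq\epsilon,\qquad|\widetilde b-b|\leq\epsilon,
 \label{eq:smoothing-close}
\end{align}
such that $\widetilde g=\widetilde h+\widetilde b^2\dd\phi^2$ is a
smooth metric on $M(W)$ with $\Ric_{\widetilde g}>\widetilde g$. The
distance functions of $\widetilde g$ and $g=h+b^2\dd\phi^2$ differ by
at most $\epsilon$.
\end{lemma}

\begin{proof}
Here constants may depend on the triple. We make three modifications,
each arbitrarily small in the sense of \eqref{eq:smoothing-close}.

\emph{Strict concavity at the boundary.}
Regarded as a function on the warped product, $b$ satisfies
$\Hess_gb|_{TW}=\Hess_hb$ and $\Hess_gb(e_\phi,e_\phi)=|\dd b|^2/b$,
and its mixed second derivatives vanish. For small $\eta>0$,
\eqref{eq:app-conformal} therefore gives
\begin{align*}
 \Ric_{e^{-2\eta b}g}
 \geq\Bigl(\frac32-C\eta+\eta\frac{|\dd b|^2}b\Bigr)g.
\end{align*}
Replace $(h,b)$ by $(e^{-2\eta b}h,e^{-\eta b}b)$ and keep the
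notation. Then $\Ric(h,b)\geq4/3$, and $|\dd b|_h$ is unchanged on
$\partial W$. Multiply the last inequality by $b$ and approach the
boundary. By \eqref{eq:app-warped}, we find that $\Hess_hb$ is negative
definite at every point of $\partial W$.

Let $\rho$ be the $h$-distance to $\partial W$. On $T\partial W$ we
have $\Hess b=|\dd b|\Hess\rho$, so $\Hess\rho$ is negative definite
there. Put $f=\rho-\rho^2$. Since
$\Hess f=(1-2\rho)\Hess\rho-2\dd\rho^2$, there is $c>0$ such that
\begin{align}
 \Hess b\leq-ch,\qquad\Hess f\leq-ch\qquad(0\leq\rho\leq\rho_0)
 \label{eq:strict-concavity}
\end{align}
for all small $\rho_0$. Because $|\dd b|<1$ on $\partial W$, we can fix
$\rho_0$ so that, in addition, $b<f$ for $0<\rho\leq\rho_0$ and
$c/\rho_0>2+\max|\Ric_h|_h$.

\emph{Opening the cone angle.}
Let $\mu:\R\to\R$ be smooth, even and convex, with $\mu(s)=|s|$ for
$|s|\geq1$. For $\tau>0$, put
\begin{align*}
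 m_\tau(u_1,u_2)=\frac{u_1+u_2}2
 -\frac\tau2\mu\Bigl(\frac{u_1-u_2}\tau\Bigr).
\end{align*}
This function is concave, and its two partial derivatives are
nonnegative with sum $1$. It lies between $\min(u_1,u_2)-\tau/2$ and
$\min(u_1,u_2)$, and it equals the minimum when $|u_1-u_2|\geq\tau$.

Define $b^\tau=m_\tau(f,b+2\tau)$ on $\{\rho\leq\rho_0\}$ and
$b^\tau=b+2\tau$ elsewhere. For small $\tau$ the two definitions agree
near $\rho=\rho_0$. The function $b^\tau$ is smooth, is positive in the
interior, equals $f$ near $\partial W$, and satisfies
$|b^\tau-b|\leq2\tau$. By \eqref{eq:strict-concavity},
\begin{align*}
 \Hess b^\tau\leq-ch,\qquad b^\tau\leq f\leq\rho_0
 \qquad(\rho\leq\rho_0).
\end{align*}
Hence $\Ric(h,b^\tau)\geq2$ on this collar, by \eqref{eq:app-warped}.
Outside the collar, $b^\tau\to b$ in $C^2$ and $b$ is bounded away from
zero. Fix $\tau$ so small that $\Ric(h,b^\tau)\geq5/4$ everywhere.

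\emph{Smoothness across the edge.}
Near $\partial W$ the metric is now
\begin{align*}
 \dd\rho^2+k_\rho+\rho^2(1-\rho)^2\dd\phi^2,
\end{align*}
where $k_\rho$ is a smooth family of metrics on $\partial W$. The
operator $S_\rho=\frac12k_\rho^{-1}\partial_\rho k_\rho$ represents
$\Hess\rho$, so $S_\rho\leq-c'<0$ for small $\rho$. For $\delta>0$, set
\begin{align}
 \chi(\rho)=\sqrt{\rho^2+\delta^2}-\delta,\qquad
 \widetilde g=\dd\rho^2+k_{\chi(\rho)}
 +\rho^2(1-\chi)^2\dd\phi^2.
 \label{eq:smooth-edge}
\end{align}
The function $\chi$ is smooth in $\rho^2$ and vanishes at zero. In the
coordinates $(x_1,x_2)=(\rho\cos\phi,\rho\sin\phi)$,
\begin{align*}
 \widetilde g=\dd x_1^2+\dd x_2^2+k_\chi
 +\frac{(1-\chi)^2-1}{\rho^2}(x_1\dd x_2-x_2\dd x_1)^2.
\end{align*}
Thus $\widetilde g$ is smooth across $\rho=0$.

We have $0\leq\chi'\leq1$, $\chi''>0$ and
$\chi'/\rho=(\rho^2+\delta^2)^{-1/2}$. The shape operator of a level
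set of $\rho$ is $\chi'S_\chi$ on $T\partial W$ and
$1/\rho-\chi'/(1-\chi)$ in the circle direction. The Riccati, Gauss and
Codazzi equations give, with errors bounded independently of $\delta$,
\begin{align*}
 \Ric_{\widetilde g}(\partial_\rho,\partial_\rho)
 &=\frac{\chi''+2\chi'/\rho}{1-\chi}-\chi''\tr S_\chi+O(1),\\
 \Ric_{\widetilde g}(e_\phi,e_\phi)
 &=\frac{\chi''+2\chi'/\rho}{1-\chi}
   -\frac{\chi'}\rho\tr S_\chi+O(1),\\
 \Ric_{\widetilde g}|_{T\partial W}
 &=-\Bigl(\chi''+\frac{\chi'}\rho\Bigr)k_\chi(S_\chi\cdot,\cdot)+O(1).
\end{align*}
All mixed components are $O(1)$. Therefore
\begin{align*}
 \Ric_{\widetilde g}\geq
 \Bigl(\frac{\min\{c',2\}}{\sqrt{\rho^2+\delta^2}}-C\Bigr)\widetilde g
 \geq2\widetilde g\qquad(\rho\leq\rho_1)
\end{align*}
for some fixed small $\rho_1$ and all small $\delta$. On
$[\rho_1/2,\rho_1]$, the function $\chi$ converges to $\rho$ in $C^2$
as $\delta\to0$. On this interval we replace $\chi$ in
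\eqref{eq:smooth-edge} by $\rho+\zeta(\rho/\rho_1)(\chi-\rho)$. For
small $\delta$, this gives a smooth metric on $M(W)$ with
$\Ric_{\widetilde g}>\widetilde g$ which satisfies
\eqref{eq:smoothing-close}.

It remains to compare distances. For either metric, it suffices to use
curves in $W\times\Sph^1$ along which $\phi$ has total variation at
most $\pi$. Indeed, on any other curve we can replace $\dot\phi$ by
$\kappa|\dot\phi|$, for a suitable constant $\kappa\in[-1,1]$, without
changing the endpoints or increasing the length. By
\eqref{eq:smoothing-close}, the two distances then differ by at most
$C\epsilon$. Starting from a smaller $\epsilon$ completes the proof.
\end{proof}

\end{document}
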